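\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{wide,label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Hh}{\mathcal H}
\newcommand{\ba}{\mathbf a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Multi-solitons for the critical Yang--Mills equation]{On multi-solitons for the energy-critical Yang--Mills equation in dimension $4+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take any compact gauge group, any $K\ge2$ instantons or anti-instantons of arbitrary charges, and any $K$ distinct speeds $\ell_k\in\R^4$ with $|\ell_k|<1$. We prove that the hyperbolic Yang--Mills equation on $\R^{1+4}$ has a smooth finite energy solution which, as $t\to+\infty$, converges up to gauge to the superposition of the corresponding Lorentz transforms, with no radiation. No symmetry, smallness or nondegeneracy is assumed. The proof combines a nonlinear, gauge invariant version of the localized energy-momentum functional of Yuan~\cite{Yuan} with a Bogomolny inequality on balls.
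\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the main result}
This article concerns the large time dynamics of Yang--Mills fields in the energy-critical dimension. Let $G$ be a closed subgroup of $U(N)$, with Lie algebra $\g$ and inner product $\la a,b\ra=-\tr(ab)$. We equip $\R^{1+4}$ with the metric $\mathbf m=\mathrm{diag}(-1,1,1,1,1)$. A connection is a $\g$-valued one-form $A$. Its covariant derivative is $D_\mu=\partial_\mu+[A_\mu,\cdot]$ and its curvature $F=F_A$ is $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]$. The Yang--Mills equation is
\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0,\qquad (t,x)\in\R\times\R^4.
\end{equation}
It conserves the energy
\[
\E(A)=\frac12\int_{\R^4}|F|^2\,dx,\qquad |F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2 .
\]
Both the equation and the energy are invariant under the scaling $A\mapsto\lambda A(\lambda t,\lambda x)$ and under gauge transformations $g\cdot A=gAg^{-1}-(dg)g^{-1}$, where $g$ takes values in $G$.

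We call \emph{instanton of sign} $\epsilon\in\{\pm1\}$ a smooth connection $Q$ on $\R^4$ such that $F_Q\in L^2$ and $*F_Q=\epsilon F_Q$. Instantons are stationary solutions of~\eqref{YM}. For $G=SU(2)$, those of charge $n\ge1$ form a family of dimension $8n-3$ modulo gauge~\cite{ADHM,DK}. By Uhlenbeck's theorem~\cite{U1}, every instanton extends to a smooth connection on a bundle over $S^4$. Hence $\E(Q)\in4\pi^2\mathbb Z$, and $Q$ has a \emph{framing}, that is, a smooth map $\theta:\{|y|\ge1\}\to G$ such that
\begin{equation}\label{decay}
|\partial^\alpha(\theta\cdot Q)(y)|\lesssim_\alpha|y|^{-3-|\alpha|}\quad\text{for all }\alpha\in\mathbb N^4 .
\end{equation}
The product of a constant element of $G$ with a framing is again a framing.

Let $Q_1,\dots,Q_K$ be instantons and let $\ell_1,\dots,\ell_K\in\R^4$ be distinct, with $|\ell_k|<1$. Set $\gamma_k=(1-|\ell_k|^2)^{-1/2}$, let $\Lambda_k$ be the dilation by $\gamma_k$ in the direction of $\ell_k$, and let
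\[
y_k(t,x)=\Lambda_k(x-\ell_kt),\qquad W_k=y_k^*Q_k .
\]
The \emph{traveling wave} $W_k$ is a Lorentz transform of $Q_k$. It solves~\eqref{YM} and has energy $\gamma_k\E(Q_k)$. Its scale and its position are included in the choice of $Q_k$. Since each soliton comes with its own gauge, we use the convex cones
\[
U_k=\Big\{(t,x):\ t>0,\ \Big(\frac xt-\ell_k\Big)\cdot(\ell_j-\ell_k)<\frac23|\ell_j-\ell_k|^2\ \text{ for all }j\ne k\Big\},
\]
with time slices $U_k(t)$. They cover $\{t>0\}$, and $U_k$ contains the ray $x=\ell_jt$ only for $j=k$.

\begin{theorem}[Existence of multi-solitons]\label{th:1}
Let $K\ge2$. For $k\in\{1,\dots,K\}$, let $Q_k$ be an instanton of any sign $\epsilon_k$ with any framing $\theta_k$, and let $|\ell_k|<1$, with $\ell_j\neq\ell_k$ for $j\ne k$. There exist $T_0>0$, a smooth solution $A$ of~\eqref{YM} on $[T_0,+\infty)\times\R^4$ and smooth maps $g_k:U_k\cap\{t\ge T_0\}\to G$ such that the following hold for all $\delta>0$.
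\begin{enumerate}
\item \emph{Convergence in energy.} We have $\E(A)=\sum_k\gamma_k\E(Q_k)$ and
\[
\Big\|F_A(t)-\sum_{k=1}^K\mathbf 1_{U_k}\,g_k^{-1}F_{W_k}g_k\,(t)\Big\|_{L^2(\R^4)}\lesssim t^{-1+\delta}.
\]
\item \emph{Convergence of the connection.} For all $k$ and all $j\ge0$,
\[
\big\|D_{W_k}^j(g_k\cdot A-W_k)(t)\big\|_{(L^2\cap L^\infty)(U_k(t))}\lesssim t^{-1+\delta},
\]
where $D^j_{W_k}$ denotes the covariant derivatives of order $j$ in $(t,x)$ with respect to $W_k$.
\item \emph{Matching of the framings.} Let $\hat g_k=\theta_k(y_k)g_k$. For $j\ne k$, the function $v\mapsto(\hat g_j\hat g_k^{-1})(t,tv)$ tends to the identity in $L^2_{\rm loc}(U_j(1)\cap U_k(1))$ as $t\to+\infty$.
\end{enumerate}
\end{theorem}

Thus the speeds, the signs, all the moduli and the relative gauge orientations of the solitons can be prescribed.

Multi-solitons of non integrable equations were first obtained by Merle~\cite{Merle} for the Schr\"odinger equation and by Martel~\cite{Martel} for the generalized Korteweg--de Vries equations. For energy-critical waves the solitons decay only algebraically, which makes the problem harder. For the scalar equation in dimension $5$, Martel and Merle~\cite{MM1,MM2} treated collinear speeds. Yuan~\cite{Yuan} treated arbitrary directions under an explicit smallness condition, which was removed in~\cite{MM3}; see~\cite{MM4} for a classification. Kadar~\cite{Kadar} constructed multi-solitons in dimension $3$. These works linearize the equation around the solitons and use the spectral properties of the linearized operator.

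For~\eqref{YM}, Krieger and Tataru~\cite{KT} proved global existence at small energy. Oh and Tataru~\cite{OT} proved the threshold conjecture, and showed that a solution which does not scatter bubbles off a Lorentz transform of a stationary solution. The known constructions of non trivial soliton dynamics are equivariant: see~\cite{KST,RR} for blow-up, \cite{J} for two concentric bubbles, and~\cite{JL} for soliton resolution in that class. Equivariance keeps all bubbles at rest at the origin. Moving instantons are studied in physics through the moduli space approximation~\cite{AS,PZ}, which is formal and is limited to slow instantons of a single sign.

To our knowledge, no solution of~\eqref{YM} asymptotic to several traveling solitons was known, even for $K=2$, $G=SU(2)$ and small speeds. Theorem~\ref{th:1} shows that every configuration of instantons with distinct speeds has to appear in a soliton resolution for~\eqref{YM}. We do not treat equal speeds, nor stationary solutions which are neither self-dual nor anti-self-dual, and we do not address uniqueness.

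\subsection{Outline of the proof}
Following~\cite{Merle,Martel,MM1,Yuan}, we solve the equation backwards from a large time $S$, prove estimates which are uniform in $S$, and let $S\to+\infty$. However, we do not linearize, and we use no modulation. The distance to a multi-soliton is measured by a part $\Phi$ of the curvature. Near the $k$-th soliton, $\Phi$ consists of the electric field in the rest frame and of the part of the magnetic field of duality opposite to $\epsilon_k$. Away from the solitons, $\Phi$ is the whole curvature.

The central idea comes from~\cite{Yuan}. There, the energy is corrected by the momentum in the direction of a field $\vec\chi$ which equals $\ell_k$ near the $k$-th soliton and is close to $x/t$ between the solitons. The variation of this functional obeys a pointwise inequality with an explicit constant, which is absorbed by a power of $t$. We apply this idea to the full stress-energy tensor $T$, and set
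\[
\Hh(t)=\int T(\partial_t,Y)\,dx-t^3\sum_k\gamma_k^{-3}\E(Q_k).
\]
The vector field $Y$ equals $\gamma_k^{-2}t^3(\partial_t+\ell_k\cdot\nabla)$ near the $k$-th soliton and $(t^2-|x|^2)(t\partial_t+x\cdot\nabla)$ between the solitons. The Lorentz invariant weight is what allows arbitrary speeds. We show that for every $\beta<4$,
\[
\Hh(t)\ge c\,t^3\|\Phi(t)\|_{L^2}^2-Ct^{3-\beta},\qquad \Hh'(t)\ge-Ct^{2-\beta}.
\]
Both bounds follow from a Bogomolny inequality on balls of radius $R$ with an error $R^{-\beta}$. Since $\beta$ can be taken larger than $3$, we get $\|\Phi\|_{L^2}\lesssim t^{-\beta/2}$. This is integrable in time, and the electric field is the time derivative of the connection. Hence the connection converges to the prescribed instanton, whatever the structure of the moduli space.

As the problem is critical, we also need bounds on derivatives. For this we commute the equation with $\prod_k(D_t+\ell_k\cdot D_x)$. This operator has constant coefficients, annihilates the curvature of each soliton, and is elliptic on the light cone. A local energy estimate then closes the argument.

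Some ingredients are borrowed from elsewhere. A slowly varying interpolation between $\ell_k$ and $x/t$ is used in~\cite{MM3}. Monotonicity formulas based on the scaling field are used for~\eqref{YM} in~\cite{OT}. The Bogomolny identity is used to measure the distance to a single equivariant instanton in~\cite{RR}. The proof of Lemma~\ref{le:bog} adapts the Chern--Simons argument for the decay of instantons~\cite{DK,D}, and Lemma~\ref{le:mor} is a covariant Morawetz estimate~\cite{Mor}.

\section{Notation and preliminaries}
\subsection{Notation}
Let $A$ be a smooth solution of~\eqref{YM} and let $v$ be a finite family of $\g$-valued functions. We write $D^jv$ for the family of all covariant derivatives of order $j$ in $(t,x)$, and $D_x^jv$ for the spatial ones. We set $D_V=V^\mu D_\mu$ and $\Box=D^\mu D_\mu$. The symbol $v\star v'$ stands for any bilinear expression with constant coefficients, and $\la y\ra=(1+|y|^2)^{1/2}$.

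Equation~\eqref{YM} and the Bianchi identity give
\begin{equation}\label{eqF}
D_tF=\mathcal A^iD_iF,\qquad \Box F_{\mu\nu}=2[F_{\mu\alpha},F_\nu{}^\alpha],
\end{equation}
where the $\mathcal A^i$ are constant symmetric matrices. Since $[D_\mu,D_\nu]v=[F_{\mu\nu},v]$, reordering the derivatives in $D^jv$ produces terms $D^pF\star D^qv$ with $p+q=j-2$. It follows that
\begin{align}
\Box D^jv&=D^j\Box v+\sum_{p+q=j}D^pF\star D^qv,\label{comm}\\
D^jF&=(\text{linear in }D_x^jF)+\sum_{p+q=j-2}D^pF\star D^qF.\label{timeF}
\end{align}

A \emph{weight} is a positive function $\omega$, bounded at each time, with $|\nabla_x\omega|\lesssim\omega$. At a fixed time, we set
\[
\|v\|_{j,\omega}=\sum_{i\le j}\|\omega D^iv\|_{L^2(\R^4)},\qquad \|v\|_j=\|v\|_{j,1},\qquad\|v\|=\|v\|_0 .
\]
Kato's inequality $|\nabla|v||\le|D_xv|$, the Sobolev inequalities and integration by parts give, with constants independent of $A$,
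\begin{equation}\label{sob}
\|\omega v\|_{L^\infty}\lesssim\|v\|_{3,\omega},\qquad
\|\omega D_x^jv\|\lesssim\|\omega v\|^{1-\frac jm}\|v\|_{m,\omega}^{\frac jm}\quad(0\le j\le m).
\end{equation}

The stress-energy tensor
\[
T_{\mu\nu}=\la F_{\mu\alpha},F_\nu{}^\alpha\ra-\tfrac14\mathbf m_{\mu\nu}\la F_{\alpha\alpha'},F^{\alpha\alpha'}\ra
\]
is divergence free. It satisfies $T_{00}=\frac12|F|^2$ and $\sum_iT_{ii}=\sum_i|F_{0i}|^2$. For a Lipschitz vector field $Y$, we have
\begin{equation}\label{mult}
\frac d{dt}\int T(\partial_t,Y)\,dx=\int\K_Y\,dx,\qquad \K_Y=-T^{\mu\nu}\partial_\mu Y_\nu .
\end{equation}

\subsection{The curvature in a moving frame}
Let $X_k=\partial_t+\ell_k\cdot\nabla$ and $(E_k)_\nu=X_k^\mu F_{\mu\nu}$. The time component of $E_k$ is determined by $E_k(X_k)=0$, and $|E_k|$ denotes the norm of the spatial part. Let $B_k$ be the restriction of $F$ to $\{t=\text{const}\}$, written in the coordinates $y_k$. We set
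\[
B_k^\pm=\tfrac12(B_k\pm\epsilon_k*B_k),\qquad\Pi_kF=(E_k,B_k^-).
\]
Thus $\Pi_k$ is a constant linear map and $\Pi_kF_{W_k}=0$. We also use the rest frame coordinates $(s,y)=(\gamma_k(t-\ell_k\cdot x),y_k)$, in which $\partial_s=\gamma_kX_k$ and $t=\gamma_k(s+\ell_k\cdot y)$.

\begin{lemma}\label{le:alg}
The following identities hold.
\begin{enumerate}
\item $T(\partial_t,X_k)=\frac12(|E_k|^2+|B_k|^2)$.
\item $D_{X_k}F_{\mu\nu}=D_\mu(E_k)_\nu-D_\nu(E_k)_\mu$ and $[D_{X_k},D_\nu]v=[(E_k)_\nu,v]$.
\item $D_t\Pi_kF=\mathcal A_k^iD_i\Pi_kF$ for some constant matrices $\mathcal A_k^i$, and $\Box\Pi_kF=F\star\Pi_kF$.
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the index $k$. Completing the square gives
\[
2(T_{00}+\ell^iT_{0i})=|E|^2+\sum_{i<j}|F_{ij}|^2-\sum_j|\ell^iF_{ij}|^2=|E|^2+|B|^2 ,
\]
which is (i). Part (ii) is the Bianchi identity and the definition of $E$.

The inverse metric is $-X\otimes X+X\otimes\ell+\ell\otimes X+\sum_i\partial_{y_i}\otimes\partial_{y_i}$, where the $\partial_{y_i}$ are taken at fixed $t$. The spatial components of~\eqref{YM} are therefore
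\[
D_XE_j=\ell^iD_XF_{ij}+\ell^iD_iE_j+(\operatorname{div}B)_j,
\]
where $\operatorname{div}$ is the covariant divergence in $y$. By (ii), $D_XF_{ij}$ and $D_XB^-$ are linear in $D_xE$. By the Bianchi identity, $\operatorname{div}B^+=\operatorname{div}B^-$, so $\operatorname{div}B=2\operatorname{div}B^-$. This proves the first identity in (iii).

Write $\Box F=\mathfrak b(F,F)$, where $\mathfrak b$ is the symmetric bilinear map given by~\eqref{eqF}. In the rest frame, $\ker\Pi$ consists of the purely spatial two-forms of duality $\epsilon$. The real two-forms of a given duality form a Lie subalgebra of $\mathfrak{so}(4)$. Hence $\mathfrak b(F',F')\in\ker\Pi$ for $F'\in\ker\Pi$. Now split $F=F'+F''$, with $F'\in\ker\Pi$ and $F''$ linear in $\Pi F$. Then $\Pi\mathfrak b(F,F)=\Pi\mathfrak b(F+F',F'')=F\star\Pi F$.
\end{proof}

By (i) and Lorentz invariance, $T(V,V')$ is a positive definite quadratic form in $F$ whenever $V$ and $V'$ are future timelike.

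\subsection{Bogomolny inequality on a ball}
We use the following form of Uhlenbeck's gauge fixing theorem.

\begin{lemma}[\cite{U2}, \cite{W}]\label{le:uhl}
There exist $f_0,C>0$ such that every smooth $\mathfrak u(N)$-valued connection on $S^3$ whose curvature has $L^2$ norm $f\le f_0$ is gauge equivalent to a connection $b$ with $\|b\|_{H^1}\le Cf$.
\end{lemma}
Indeed, $S^3$ is simply connected, so the weak compactness theorem gives a gauge in which the connection is bounded in $H^1$ and small in $L^4$. The local slice theorem then gives a gauge with $d^*b=0$ and $\|b\|_{L^4}$ small. In this gauge, $\|b\|_{H^1}\lesssim\|db\|_{L^2}\lesssim f+\|b\|_{L^4}\|b\|_{H^1}$.

\begin{lemma}\label{le:bog}
Let $0<\beta<4$. There exists $\eta>0$ such that for every $R_0>0$ there are $C,R_1>0$ with the following property. Let $R\ge R_1$ and $\E\in4\pi^2\mathbb Z$. Let $B=B^++B^-$ be the curvature of a smooth connection on $\{|y|\le R\}\subset\R^4$, split by duality for either orientation. Set
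\[
\Gamma(r)=\E-\frac12\int_{|y|<r}\big(|B^+|^2-|B^-|^2\big),\qquad\mathcal D=\frac12\int_{|y|<R}|B|^2-\E .
\]
If $|\Gamma|\le\eta$ on $[R_0,R]$, then
\begin{gather}
\mathcal D\ge\frac14\int_{|y|<R}|B^-|^2-CR^{-\beta},\label{bog1}\\
\int_{r<|y|<R}|B|^2\le C\big(\max(\mathcal D,0)+r^{-\beta}\big)\quad\text{for }R_0\le r\le R.\label{bog2}
\end{gather}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Isoperimetric inequality. Let $B_{\rm tan}$ be the part of $B$ tangential to the spheres. For $r\in[R_0,R]$ and $\eta$ small, we claim that
\begin{equation}\label{iso}
|\Gamma(r)|\le\Big(\frac14+C\sqrt\eta\Big)f^2,\qquad f^2=r\int_{|y|=r}|B_{\rm tan}|^2 .
\end{equation}
By scaling we may take $r=1$. If $f^2\ge4\eta$, the claim is trivial. Otherwise, let $b$ be given by Lemma~\ref{le:uhl} for the restriction of the connection to $S^3$, and let
\[
\mathrm{CS}(b)=-\frac12\int_{S^3}\tr\Big(b\wedge db+\frac23b\wedge b\wedge b\Big).
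\]
A gauge transformation on $S^3$ changes $\mathrm{CS}$ by an element of $4\pi^2\mathbb Z$. By Stokes' formula, we obtain $\Gamma(1)+\mathrm{CS}(b)\in4\pi^2\mathbb Z$.

The eigenvalues of $*d$ on coclosed one-forms of $S^3$ have modulus at least $2$. Hence $|\int\tr(b\wedge db)|\le\frac12\|db\|_{L^2}^2$. Moreover $\|db\|_{L^2}\le f+Cf^2$, so $|\mathrm{CS}(b)|\le\frac14f^2+Cf^3$. Both $\Gamma(1)$ and $\mathrm{CS}(b)$ are small, so their sum is zero, and~\eqref{iso} follows.

\textbf{Step 2.} Decay of $\Gamma$. By duality, $|B^\pm_{\rm tan}|^2=\frac12|B^\pm|^2$. Thus, for every $\kappa>0$,
\[
|B_{\rm tan}|^2\le\frac{1+\kappa}2|B^+|^2+C_\kappa|B^-|^2 .
\]
Choose $\kappa$ and $\eta$ such that $\beta(\frac14+C\sqrt\eta)(1+\kappa)\le1$. Then~\eqref{iso} gives
\[
\beta\Gamma(r)\le-r\Gamma'(r)+Cr\int_{|y|=r}|B^-|^2 .
\]
Integrating from $R_0$, we find
\begin{equation}\label{Gam}
\Gamma(r)\le Cr^{-\beta}+C\int_{|y|<r}\Big(\frac{|y|}r\Big)^\beta|B^-|^2 .
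\end{equation}

\textbf{Step 3.} Conclusion. For every $r\in[R_0,R]$,
\begin{equation}\label{Did}
\mathcal D+\Gamma(r)=\int_{|y|<r}|B^-|^2+\frac12\int_{r<|y|<R}|B|^2\ge\frac12\int_{|y|<R}|B^-|^2 .
\end{equation}
We average this over $r\in[R/L,R]$ with the measure $dr/(r\log L)$. By~\eqref{Gam}, the average of $\Gamma$ is at most
\[
C(L/R)^\beta+\frac C{\log L}\int_{|y|<R}|B^-|^2 .
\]
Fixing $L$ large and $R_1=LR_0$, we obtain~\eqref{bog1}. Then~\eqref{bog2} follows from the equality in~\eqref{Did}, together with~\eqref{Gam} and~\eqref{bog1}.
\end{proof}

\subsection{Two linear estimates}
In this subsection, $v$ and $u$ are smooth and all their covariant derivatives are in $L^2$, locally uniformly in time.

\begin{lemma}\label{le:ell}
Let $\omega$ be a weight and let $X=\partial_t+\vec\chi\cdot\nabla$, with $\sup|\vec\chi|<1$ and $\nabla_{t,x}\vec\chi$ bounded. If $F$ is bounded, then
\[
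\|\omega D^2v\|\lesssim\|\omega DD_Xv\|+\|\omega\Box v\|+\|v\|_{1,\omega}.
\]
\end{lemma}
\begin{proof}
We substitute $D_t=D_X-\chi^iD_i$. Up to errors $O(|DD_Xv|+|Dv|+|v|)$, every component of $D^2v$ is a bounded combination of those of $D_x^2v$, and $\Box v$ equals $c^{ij}D_iD_jv$. Here $c^{ij}=\delta^{ij}-\chi^i\chi^j$ is uniformly positive definite. Two integrations by parts give
\[
\int\omega^2c^{ij}\la D_iD_jv,D_lD_lv\ra=\int\omega^2c^{ij}\la D_lD_iv,D_lD_jv\ra+O\big(\|v\|_{1,\omega}(\|\omega D_x^2v\|+\|v\|_{1,\omega})\big),
\]
and the result follows.
\end{proof}

For $t\ge1$, we define $w>0$ by
\[
w^2=t^{-\frac54}+\sum_k\la y_k\ra^{-\frac54}.
\]
Then $w\lesssim1$, and both $w$ and $w^{-2}$ are weights.

\begin{lemma}[Local energy estimate]\label{le:mor}
Let $1\le t\le S$ and assume that $|F|\lesssim w^2$ on $[t,S]\times\R^4$. Then, with a constant independent of $t$ and $S$,
\[
\|Du(t)\|^2+\int_t^S\|wDu\|^2\lesssim\|u(S)\|_1^2+\|wu(t)\|^2+\int_t^S\big(\|wu\|^2+\|w^{-1}\Box u\|^2\big).
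\]
\end{lemma}
\begin{proof}
Let $\Theta_{\mu\nu}=\la D_\mu u,D_\nu u\ra-\frac12\mathbf m_{\mu\nu}\la D^\alpha u,D_\alpha u\ra$. Then
\[
\partial^\mu\Theta_{\mu\nu}=\la\Box u,D_\nu u\ra+\la D^\mu u,[F_{\mu\nu},u]\ra .
\]
Let $h(y)=\la y\ra-c_0\la y\ra^{3/4}$. Computing the radial and tangential eigenvalues of the Hessian, we see that for $c_0>0$ small there is $c_1>0$ with $\nabla^2h\ge2c_1\la y\ra^{-5/4}$. In the $k$-th rest frame, set
\[
V=\nabla_yh,\qquad\varrho=\tfrac12\Delta h-c_1\la y\ra^{-\frac54},\qquad
J^k_\mu=\Theta_{\mu\nu}V^\nu+\varrho\la u,D_\mu u\ra-\tfrac12(\partial_\mu\varrho)|u|^2 .
\]
In that frame,
\begin{align*}
\partial^\mu J^k_\mu={}&\partial_i\partial_jh\,\la D_iu,D_ju\ra+c_1\la y\ra^{-\frac54}\big(|D_su|^2-|D_yu|^2\big)\\
&-\tfrac12(\Delta\varrho)|u|^2+\la\Box u,D_Vu+\varrho u\ra+\la D^\mu u,[F_{\mu\nu}V^\nu,u]\ra .
\end{align*}
The first line is at least $c\la y_k\ra^{-5/4}|Du|^2$. Moreover, $|V|\lesssim1$, $|\varrho|\lesssim w$ and $|\nabla\varrho|+|\Delta\varrho|\lesssim w^2$. For a large constant $L$, let
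\[
\mathcal I(t)=(L-t^{-\frac14})\int\Theta_{00}\,dx-\sum_k\int J_0^k\,dx,
\]
where the components now refer to the original frame. Then $c\|Du\|^2-C\|wu\|^2\le\mathcal I\le C\|u\|_1^2$, and
\[
\mathcal I'\ge c\|wDu\|^2-C\int\Big(\big(|\Box u|+w^2|u|\big)|Du|+w|u||\Box u|+w^2|u|^2\Big).
\]
We apply the Cauchy--Schwarz inequality and integrate on $[t,S]$.
\end{proof}

\section{Approximate $K$-soliton data}\label{s:data}
We fix $\sigma>0$ so small that, for all $k$, the cone $\{|y_k|\le5\sigma t\}$ is contained in $U_k$ and does not meet $U_j$ for $j\neq k$. We also require $\sigma\le\sigma_0$, where $\sigma_0$ is the constant of Lemma~\ref{le:Y} below, which depends only on the speeds. Let
\[
\Omega=\{(t,x):\ |y_k|\ge\sigma t\text{ for all }k\},
\]
with time slices $\Omega(t)$. Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,3]$ and to $0$ on $[4,+\infty)$.

\subsection{The data at time $S$}
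Let $S\ge\max(1,\sigma^{-1})$. We build a $G$-bundle over $\{t=S\}$ from an \emph{exterior chart} $\{|y_k|>1\text{ for all }k\}$ and from the $K$ charts $U_k(S)$. The transition map from the $k$-th chart to the exterior one is $\theta_k(y_k)$. In the exterior chart, let
\[
\bar A=\sum_k\zeta\Big(\frac{|y_k|}{\sigma S}\Big)\,y_k^*(\theta_k\cdot Q_k)\Big|_{t=S}.
\]
In the $k$-th chart, $\bar A$ coincides with the restriction $W_k(S)$ of $W_k$ to $\{t=S\}$ for $1<|y_k|\le3\sigma S$. It therefore extends to a smooth connection on the whole bundle. The bundle is trivial because $\R^4$ is contractible, so we may regard $\bar A$ as a global one-form.

Let $\bar F$ be the curvature of $\bar A$. Set $\bar E_i=-\ell_k^j\bar F_{ji}$ for $|y_k|\le5\sigma S$, and $\bar E=0$ elsewhere. By~\eqref{decay}, for all $j$,
\begin{equation}\label{dataA}
\|D^j_{W_k,x}(\bar A-W_k(S))\|_{(L^2\cap L^\infty)(U_k(S))}\lesssim S^{-1},\qquad
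\|D_x^j\bar F\|_{L^2(\Omega(S))}\lesssim S^{-2},
\end{equation}
where the first norm is taken in the $k$-th chart. Moreover, $D_x^j\bar F$ is bounded in $L^2\cap L^\infty$ uniformly in $S$.

\begin{lemma}\label{le:data}
There exists a smooth one-form $E$ satisfying the constraint $D^iE_i=0$ with respect to $\bar A$, and such that $\|D_x^j(E-\bar E)\|\lesssim S^{-2}$ for all $j$.
\end{lemma}
\begin{proof}
For $|y_k|\le3\sigma S$, the pair $(\bar A,\bar E)$ is the Cauchy data of $W_k$. Hence $\rho=D^i\bar E_i$ is supported in the annuli $3\sigma S\le|y_k|\le4\sigma S$. There, $\rho$ and all its derivatives are $O(S^{-5})$. In particular, $\|\rho\|_{L^{4/3}}\lesssim S^{-2}$.

By Kato's inequality, $\|\phi\|_{L^4}\lesssim\|D_x\phi\|$ for compactly supported $\phi$. The Lax--Milgram theorem thus gives a solution of $D^iD_i\phi=-\rho$ with $\|\phi\|_{L^4}+\|D_x\phi\|\lesssim S^{-2}$, and $\phi$ is smooth. The form $v=D_x\phi$ solves
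\[
D^iv_i=-\rho,\qquad D_iv_j-D_jv_i=[\bar F_{ij},\phi].
\]
All derivatives of $\bar F$ are bounded in $L^4\cap L^\infty$. We apply interior estimates for this elliptic system on unit balls and sum over a covering. By induction on $j$, this gives $\|D_x^jv\|\lesssim S^{-2}$. We set $E=\bar E+v$.
\end{proof}

\subsection{The Cauchy problem}\label{s:cauchy}
We solve~\eqref{YM} with data $A_i(S)=\bar A_i$ and $F_{0i}(S)=E_i$, in the gauge $A_0=0$. The equations $\partial_tA_i=F_{0i}$ and $D_tF=\mathcal A^iD_iF$ form a semilinear symmetric hyperbolic system for $(A-\bar A,F)$. We use the Sobolev spaces $H^j$ defined by $\bar A$, which is flat outside a compact set. By the classical theory~\cite{Kato}, there is a unique local solution belonging to $H^j$ for all $j$, and it can be continued as long as these norms stay bounded. The constraint and the relation between $A$ and $F_{ij}$ are propagated, so $A$ solves~\eqref{YM}.

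For $j\ge8$, the energy estimate for $D_x^{j+1}F$, together with~\eqref{timeF} and~\eqref{sob}, gives
\begin{equation}\label{persist}
\Big|\frac d{dt}\|D_x^{j+1}F\|^2\Big|\lesssim\|F\|_j^2\,\|D_x^{j+1}F\|,\qquad
\|F\|_{j+1}\lesssim\|D_x^{j+1}F\|+\|F\|_j+\|F\|_j^2 .
\end{equation}
Thus, on a bounded time interval, a bound on $\|F\|_8$ propagates bounds on all the norms $\|F\|_j$. Since $\partial_tA_i=F_{0i}$, it also bounds $A-\bar A$ in every $H^j$. The solution can therefore be continued as long as $\|F\|_8$ is bounded.

From now on, $A$ denotes this solution. All implicit constants are independent of $S$.

\section{Decomposition around the traveling instantons}
Let $\varphi_k=\zeta(3|y_k|/(\sigma t))$ and $\varphi_0=1-\sum_{k\ge1}\varphi_k$. We define
\[
\Phi=(\varphi_0F,\ \varphi_1\Pi_1F,\ \dots,\ \varphi_K\Pi_KF),\qquad X=\varphi_0\partial_t+\sum_{k\ge1}\varphi_kX_k .
\]
Thus $\Phi=M(x/t)F$, where the smooth matrix $M$ is locally constant outside $\Omega$. The field $X$ satisfies the assumptions of Lemma~\ref{le:ell} for $t\ge1$.

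\begin{lemma}[Properties of the decomposition]\label{le:dec}
The following hold for $t\ge1$.
\begin{enumerate}
\item \emph{Algebraic properties.} The form $X^\mu F_{\mu\nu}$ is a constant linear function of $\Phi$. On $U_k$, the same is true of $\Pi_kF$.
\item \emph{Equations of $\Phi$.} For some constant matrices $\mathcal B^i$,
\begin{equation}\label{eqPhi}
D_t\Phi=\mathcal B^iD_i\Phi+\mathbf R_1,\qquad\Box\Phi=F\star\Phi+\mathbf R_2,
\end{equation}
where $|D^j\mathbf R_1|$ and $|D^{j-1}\mathbf R_2|$ are $O\big(t^{-1}\mathbf 1_\Omega\sum_{i\le j}|D^iF|\big)$.
\item \emph{Estimates at time $S$.} For all $j$,
\begin{equation}\label{init}
\|F(S)\|_j\lesssim1,\qquad\|\Phi(S)\|_j+\|D^jF(S)\|_{L^2(\Omega(S))}\lesssim S^{-2}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the definitions, since $\varphi_0+\varphi_k=1$ on $U_k$. Part (ii) follows from~\eqref{eqF} and Lemma~\ref{le:alg}; the remainders come from derivatives of the cut-offs.

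At time $S$ and for $|y_k|\le\sigma S$, we have $B_k^-=0$, and the spatial part of $E_k$ is $E-\bar E$. Hence~\eqref{dataA} and Lemma~\ref{le:data} give~\eqref{init} for spatial derivatives. Time derivatives are eliminated by~\eqref{timeF} and~\eqref{eqPhi}, by induction on $j$.
\end{proof}

The next lemma replaces modulation theory. Let $g_k$ be the gauge transformation on $U_k\cap\{t\le S\}$ which gives the $k$-th chart at $t=S$ and satisfies $(g_k\cdot A)(X_k)=0$. It is well defined by parallel transport along $X_k$. Indeed, $U_k$ is a convex cone containing $(1,\ell_k)$, so it is invariant under the forward flow of $X_k$. We set
\[
\ba_k=g_k\cdot A-W_k .
\]

\begin{lemma}\label{le:gauge}
Let $m\ge4$ and $0<\nu<1$. Assume that $\|\Phi(t)\|_m\lesssim t^{-1-\nu}$ on $[t_0,S]$, where $t_0\ge1$. Then, on the same interval,
\[
\|D_{W_k}^j\ba_k(t)\|_{(L^2\cap L^\infty)(U_k(t))}\lesssim t^{-\nu}\quad\text{for }j\le m-3 .
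\]
In particular, $\|g_kFg_k^{-1}-F_{W_k}\|_{L^2(U_k(t))}\lesssim t^{-\nu}$, and $|D^jF|\lesssim1$ on $\R^4$ for $j\le m-4$.
\end{lemma}
\begin{proof}
We work in the gauge $g_k$. We have $W_k(X_k)=0$, and the coefficients of $W_k$ are constant along $X_k$. Hence $\ba_k(X_k)=0$, $X_k\ba_k=E_k$, and $X_k$ commutes with $D_{W_k}$. Therefore
\[
D^j_{W_k,x}\ba_k(t,x)=D^j_{W_k,x}\ba_k\big(S,x+(S-t)\ell_k\big)-\int_t^SD^j_{W_k,x}E_k\big(t',x+(t'-t)\ell_k\big)\,dt' .
\]
The first term is $O(S^{-1})$ in $L^2\cap L^\infty$ by~\eqref{dataA}.

We argue by induction on $j$. Suppose that $D^i_{W_k}\ba_k$ is bounded for $i<j$. Since $D=D_{W_k}+[\ba_k,\cdot]$, Lemma~\ref{le:dec}(i) gives $|D^j_{W_k}E_k|\lesssim\sum_{i\le j}|D^i\Phi|$ on $U_k$. By~\eqref{sob}, this is $O(t^{-1-\nu})$ in $L^2\cap L^\infty$ for $j\le m-3$. The estimate for spatial derivatives of order $j$ follows by integration. Any other derivative of $\ba_k$ of order $j$ is a linear combination of these and of $D_{W_k}^{j-1}X_k\ba_k=D^{j-1}_{W_k}E_k$.

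The last assertions hold because the $U_k$ cover $\{t>0\}$ and the covariant derivatives of $F_{W_k}$ are bounded.
\end{proof}

\section{Proof of Theorem~\ref{th:1}}
The theorem is a consequence of the following uniform estimates.

\begin{proposition}\label{pr:main}
Let $m\ge K+8$ and $\frac{15}4\le\beta<4$. There exist $T_{m,\beta}\ge\max(1,\sigma^{-1})$ and $C>0$ such that for every $S>T_{m,\beta}$, the solution defined in \S\ref{s:cauchy} exists on $[T_{m,\beta},S]$ and satisfies on this interval
\begin{equation}\label{unif}
\|F(t)\|_m\le C,\qquad\|\Phi(t)\|_j\le Ct^{-\frac\beta2(1-\frac jm)}\quad\text{for }0\le j\le m-1 .
\end{equation}
\end{proposition}

\subsection{Proof of Theorem~\ref{th:1}, assuming Proposition~\ref{pr:main}}
Let $T_0=T_{K+8,15/4}$ and $S_n\to+\infty$. Let $A_n$ be the corresponding solutions on $[T_0,S_n]$, with associated $F_n$, $\Phi_n$, $g_{k,n}$ and $\ba_{k,n}$. They do not depend on $m$ or $\beta$.

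Fix $j$ and $0<\delta<1$. We apply~\eqref{unif} with $m$ large and $\beta$ close to $4$, and we use~\eqref{persist} on the bounded interval between $T_0$ and $T_{m,\beta}$. Then we apply Lemma~\ref{le:gauge}. We obtain on $[T_0,S_n]$, uniformly for $n$ large,
\begin{equation}\label{unifn}
\|F_n\|_j\lesssim1,\qquad\|\Phi_n\|_j\lesssim t^{-2+\delta},\qquad\|D^j_{W_k}\ba_{k,n}\|_{(L^2\cap L^\infty)(U_k(t))}\lesssim t^{-1+\delta}.
\end{equation}

We put $A_n$ in the radial gauge centered at $(T_0,0)$. With $z=(t-T_0,x)$ as coordinate, this gives
\[
(A_n)_\nu(z)=\int_0^1\lambda z^\mu(F_n)_{\mu\nu}(\lambda z)\,d\lambda .
\]
All covariant derivatives of $F_n$ are uniformly bounded. By induction, all derivatives of $A_n$ are bounded on compact subsets of $[T_0,+\infty)\times\R^4$. Since
\[
dg_{k,n}=g_{k,n}A_n-(W_k+\ba_{k,n})g_{k,n},
\]
the same holds for $g_{k,n}$ on compact subsets of $U_k\cap\{t\ge T_0\}$. Along a subsequence, $A_n\to A$ and $g_{k,n}\to g_k$ in $C^\infty_{\rm loc}$. The limit $A$ solves~\eqref{YM} and satisfies~\eqref{unifn}. This proves (ii).

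The estimate in (i) follows from (ii), because $\|F_{W_j}\|_{L^2(U_k(t))}\lesssim t^{-2}$ for $j\ne k$. The energy of $A$ is conserved, and its value is obtained by letting $t\to+\infty$.

It remains to prove (iii). Let $\mathcal O$ be a ball with closure in $U_j(1)\cap U_k(1)$, and let $h_n=\hat g_{j,n}\hat g_{k,n}^{-1}$. For $x\in t\mathcal O$ and $t$ large,
\[
\hat g_{k,n}\cdot A_n=y_k^*(\theta_k\cdot Q_k)+\theta_k\ba_{k,n}\theta_k^{-1}.
\]
By~\eqref{decay} and~\eqref{unifn}, this is $O(t^{-1+\delta})$ in $L^2(t\mathcal O)$, and likewise for $j$. Since $|dh_n|\lesssim|\hat g_{j,n}\cdot A_n|+|\hat g_{k,n}\cdot A_n|$, we obtain
\[
\Big\|\frac d{dt}h_n(t,t\,\cdot)\Big\|_{L^2(\mathcal O)}\lesssim t^{-3+\delta}.
\]
At time $S_n$, both $\hat g_{j,n}$ and $\hat g_{k,n}$ give the exterior chart, so $h_n(S_n)=\mathrm{Id}$. Thus $\|h_n(t,t\,\cdot)-\mathrm{Id}\|_{L^2(\mathcal O)}\lesssim t^{-2+\delta}$, and we let $n\to+\infty$. \qed

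\subsection{Bootstrap setting}
We now prove Proposition~\ref{pr:main}. Fix $m$ and $\beta$. Let $T_1$ be a large number to be chosen, and let $S>T_1$. Let $T^*\in[T_1,S]$ be the smallest time such that the solution exists on $(T^*,S]$ and satisfies there
\begin{equation}\label{BS}
\|\Phi(t)\|_m\le t^{-\frac54}.
\end{equation}
By~\eqref{init}, $T^*<S$ if $T_1$ is large. In \S\ref{s:energy} and \S\ref{s:high} we work on $(T^*,S]$, with constants independent of $T_1$, $T^*$ and $S$. Lemma~\ref{le:gauge} with $\nu=\frac14$ gives
\begin{equation}\label{BS2}
|D^jF|\lesssim1\quad(j\le m-4),\qquad\|g_kFg_k^{-1}-F_{W_k}\|_{L^2(U_k(t))}\lesssim t^{-\frac14}.
\end{equation}

\subsection{Energy functional}\label{s:energy}
We first construct the multiplier. Recall that $\K_Y$ is defined in~\eqref{mult}.

\begin{lemma}\label{le:Y}
There exist $\sigma_0>0$ and a vector field $Y$ on $\{t>0\}$, homogeneous of degree $3$ and Lipschitz on time slabs, such that for all two-forms $F$ the following hold.
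\begin{enumerate}
\item $Y=\gamma_k^{-2}t^3X_k$ for $|y_k|\le\sigma_0t$.
\item $t^3|F|^2\lesssim T(\partial_t,Y)\lesssim t^3|F|^2$.
\item $\K_Y\ge0$ almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Inside the light cone. Let $Y_0=(t^2-|x|^2)(t\partial_t+x\cdot\nabla)$ for $|x|<t$, and $Y_0=0$ elsewhere. On the axis $x=0$,
\[
\K_{Y_0}=t^2\Big(3T_{00}-\sum_iT_{ii}\Big)\ge\frac12t^2|F|^2 .
\]
The field $Y_0$ is Lorentz invariant. Hence $\K_{Y_0}$ is positive definite at every point of the open cone $|x|<t$.

\textbf{Step 2.} Freezing the direction. We work in the $k$-th rest frame, where $Y_0=(s^2-|y|^2)(s\partial_s+y\cdot\nabla_y)$. Let $\kappa>0$ be small. Choose a smooth function $\psi$ with values in $[0,1]$, equal to $0$ near $0$ and to $1$ on $[\kappa/2,+\infty)$, and such that $|r\psi'(r)|\le\kappa$. This is possible because $dr/r$ is not integrable at $0$. For $|y|\le\kappa s$, we replace $Y_0$ by
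\[
Y_1=(s^2-\psi|y|^2)(s\partial_s+\psi\,y\cdot\nabla_y),\qquad\psi=\psi(|y|/s).
\]
Up to errors $O(\kappa s^2)$, we have $\partial_sY_1^0=3s^2$ and $\partial_iY_1^j=\psi s^2\delta_{ij}$, and the other derivatives vanish. Thus, in the rest frame and for $\kappa$ small,
\[
\K_{Y_1}=s^2\Big(3T_{00}-\psi\sum_iT_{ii}+O(\kappa)|F|^2\Big)\ge\frac14s^2|F|^2 .
\]

\textbf{Step 3.} Changing the weight. We have $Y_1=s^3\partial_s$ for $|y|\le\kappa's$, for some $\kappa'>0$. Choose $\tilde\psi$ like $\psi$, but equal to $1$ on $[\kappa'/2,+\infty)$. For $|y|\le\kappa's$, we replace $Y_1$ by
\[
Y_2=\tau^3\partial_s,\qquad\tau=s+\big(1-\tilde\psi(|y|/s)\big)\,\ell_k\cdot y .
\]
Then $\partial_s\tau=1+O(\kappa)$ and $|\nabla_y\tau|\le|\ell_k|+O(\kappa)$. For $\kappa$ small, the vector $V^\mu=-\partial^\mu\tau$ is future timelike, so $\K_{Y_2}=3\tau^2T(V,\partial_s)$ is positive definite. Near $y=0$ we have $\tau=t/\gamma_k$, and so $Y_2=\gamma_k^{-2}t^3X_k$.

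\textbf{Step 4.} The exterior region. We perform these modifications for every $k$. For $\kappa$ small, they take place in disjoint cones contained in $\{|x|<r_1t\}$ for some $r_1<1$. The resulting field $\tilde Y$ vanishes for $|x|\ge t$. For $|x|<t$, it is smooth and future timelike, and $\K_{\tilde Y}$ is positive definite.

Let $r_1<r_2<1$, and let $\xi\ge0$ be smooth, equal to $0$ on $[0,r_1]$ and to $1$ on $[r_2,+\infty)$. For $c>0$, set
\[
Y=\tilde Y+c\,t^3\xi(|x|/t)\,\partial_t .
\]
The new term contributes $3ct^2\xi T_{00}\ge0$ to $\K_Y$, plus an error $O(ct^2|F|^2)$ supported in $r_1t\le|x|\le r_2t$. On that set, $\K_{\tilde Y}\gtrsim t^2|F|^2$ by homogeneity and compactness. Hence (iii) holds for $c$ small. The lower bound in (ii) comes from $\tilde Y$ for $|x|\le r_2t$, and from the new term for $|x|\ge r_2t$. The upper bound is clear.
\end{proof}

We define
\[
\Hh(t)=\int T(\partial_t,Y)\,dx-t^3\sum_k\gamma_k^{-3}\E(Q_k).
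\]

\begin{lemma}\label{le:H}
If $T_1$ is large enough, the following hold on $(T^*,S]$.
\begin{enumerate}
\item \emph{Bound.} $\Hh(S)\le CS^{-1}$.
\item \emph{Coercivity.} $\Hh(t)\ge c\,t^3\big(\|\Phi\|^2+\|F\|^2_{L^2(\Omega(t))}\big)-Ct^{3-\beta}$.
\item \emph{Time variation.} $-\Hh'(t)\le Ct^{2-\beta}$.
\end{enumerate}
Consequently,
\begin{equation}\label{low}
\|\Phi(t)\|\lesssim t^{-\frac\beta2},\qquad\|w^{-2}F(t)\|\lesssim1 .
\end{equation}
\end{lemma}
\begin{proof}
Since $dx=\gamma_k^{-1}dy_k$, Lemma~\ref{le:alg}(i) gives
\[
I_k:=\int_{|y_k|<\sigma t}T(\partial_t,X_k)\,dx-\frac{\E(Q_k)}{\gamma_k}=\frac12\int_{|y_k|<\sigma t}|E_k|^2\,dx+\frac{\mathcal D_k}{\gamma_k},
\]
where $\mathcal D_k=\frac12\int_{|y_k|<\sigma t}|B_k|^2\,dy_k-\E(Q_k)$. For $|y_k|\le\sigma t$, Lemma~\ref{le:Y}(i) gives $\K_Y=3\gamma_k^{-2}t^2T(\partial_t,X_k)$. Thus, by~\eqref{mult},
\begin{equation}\label{HH}
\Hh=t^3\sum_k\gamma_k^{-2}I_k+\int_{\Omega(t)}T(\partial_t,Y),\qquad
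\Hh'=3t^2\sum_k\gamma_k^{-2}I_k+\int_{\Omega(t)}\K_Y .
\end{equation}
At time $S$, we have $B_k=F_{Q_k}$ for $|y_k|\le\sigma S$, so $\mathcal D_k\le0$. Part (i) then follows from~\eqref{init}.

We apply Lemma~\ref{le:bog} to $B_k$, with $R=\sigma t$, $\E=\E(Q_k)$ and the orientation given by $\epsilon_k$. By~\eqref{BS2},
\[
\Gamma(r)=\frac12\int_{|y|>r}|F_{Q_k}|^2+O(t^{-\frac14})\quad\text{for }r\le\sigma t .
\]
So the assumption $|\Gamma|\le\eta$ holds for a fixed $R_0$ and for $T_1$ large. From~\eqref{bog1},
\begin{equation}\label{Ik}
I_k\ge c\int_{|y_k|<\sigma t}|\Pi_kF|^2\,dx-Ct^{-\beta}.
\end{equation}
Parts (ii) and (iii) follow from~\eqref{HH}, \eqref{Ik} and Lemma~\ref{le:Y}.

We integrate (iii) on $[t,S]$. Since $3<\beta<4$, we get $\Hh(t)\lesssim t^{3-\beta}$. By (ii),
\[
\|\Phi\|^2+\|F\|^2_{L^2(\Omega(t))}\lesssim t^{-\beta}.
\]
By~\eqref{HH} and~\eqref{Ik}, we also have $\mathcal D_k\le Ct^{-\beta}$ for each $k$. Then~\eqref{bog2} gives
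\[
\int_{r<|y_k|<\sigma t}|F|^2\lesssim r^{-\beta}\quad\text{for }R_0\le r\le\sigma t .
\]
Finally, $w^{-4}\le\min(t,\la y_k\ra)^{5/2}$ and $\beta>\frac52$. Summing over dyadic values of $r$, and using that $F$ is bounded for $|y_k|\le R_0$, we obtain $\|w^{-2}F\|\lesssim1$.
\end{proof}

\subsection{Higher order estimates}\label{s:high}
The next lemma improves~\eqref{BS}.

\begin{lemma}\label{le:high}
On $(T^*,S]$, we have $\|F(t)\|_{m,w^{-2}}\lesssim1$ and $\|\Phi(t)\|_m\lesssim t^{-\frac{11}8}$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Weighted bound on $F$. Let $\omega=w^{-2}$. If $p+q\le m$, then $\min(p,q)\le m-4$. So~\eqref{BS2} gives
\[
\|\omega D^pF\star D^qF\|\lesssim\|F\|_{\max(p,q),\omega}.
\]
By~\eqref{timeF} and induction, $\|F\|_{j,\omega}\lesssim\sum_{i\le j}\|\omega D_x^iF\|$ for $j\le m$. Hence, by~\eqref{sob}, for every $\kappa>0$,
\[
\|F\|_{m-1,\omega}\le\kappa\|F\|_{m,\omega}+C_\kappa\|\omega F\| .
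\]
We apply Lemma~\ref{le:ell} to $v=D^{m-2}F$ and to the field $X$. By~\eqref{eqF} and~\eqref{comm}, $\|\omega\Box v\|\lesssim\|F\|_{m-2,\omega}$. By the Bianchi identity and Lemma~\ref{le:dec}(i), $D_XF$ is a linear combination of $D\Phi$ and of products of $\nabla_{t,x}X$ with $F$. Thus
\[
\|F\|_{m,\omega}\lesssim\|\Phi\|_{m,\omega}+\|F\|_{m-1,\omega}.
\]
Since $\omega\le t^{5/4}$, \eqref{BS} gives $\|\Phi\|_{m,\omega}\le1$. With~\eqref{low}, we conclude that $\|F\|_{m,w^{-2}}\lesssim1$.

On $\Omega$, $w^2$ is comparable to $t^{-5/4}$. Using~\eqref{sob} and Lemma~\ref{le:dec}(ii), we deduce that
\begin{equation}\label{Fw}
\begin{gathered}
|D^jF|\lesssim w^2\quad(j\le m-3),\qquad\|D^jF\|_{L^2(\Omega(t))}\lesssim t^{-\frac54}\quad(j\le m),\\
\|\mathbf R_1\|_m+\|\mathbf R_2\|_{m-1}\lesssim t^{-\frac94}.
\end{gathered}
\end{equation}

\textbf{Step 2.} Products and interpolation for $\Phi$. From now on, $\omega\in\{1,w\}$. We claim that
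\begin{equation}\label{prod}
\big\|\omega w^{-2}|D^pF||D^q\Phi|\big\|\lesssim\|\Phi\|_{m-1,\omega}\quad\text{for }p+q\le m-1 .
\end{equation}
If $p\le m-3$, this follows from~\eqref{Fw}. Otherwise $q\le1$, and we use $\|w^{-2}D^pF\|\lesssim1$ and $\|\omega D^q\Phi\|_{L^\infty}\lesssim\|\Phi\|_{4,\omega}$.

By the first equation in~\eqref{eqPhi}, $D^j\Phi$ is a linear combination of $D_x^j\Phi$, of $D^{j-1}\mathbf R_1$, and of terms $D^pF\star D^q\Phi$ with $p+q=j-2$. For $j\le m-1$ the factors $D^pF$ are bounded. By induction,
\begin{equation}\label{timePhi}
\|\Phi\|_{j,\omega}\lesssim\sum_{i\le j}\|\omega D_x^i\Phi\|+t^{-\frac94}\quad\text{for }j\le m-1 .
\end{equation}
We combine this with~\eqref{sob}, \eqref{low} and $\beta\ge\frac{15}4$. For every $\kappa>0$,
\begin{equation}\label{intPhi}
\|\Phi\|_{m-1,\omega}\le\kappa\|\Phi\|_{m,\omega}+C_\kappa t^{-\frac{15}8}.
\end{equation}

\textbf{Step 3.} The commuted unknown. Let $P_0=\mathrm{Id}$ and $P_j=D_{X_j}P_{j-1}$ for $1\le j\le K$. We set
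\[
u=D^{m-K-1}P_KF,
\]
and we claim that
\begin{equation}\label{recover}
\|\Phi\|_{m,\omega}\lesssim\|\omega Du\|+t^{-\frac{15}8}.
\end{equation}
For $1\le j\le K$, we apply Lemma~\ref{le:ell} with the constant field $X_j$ to $v=D^{m-j-1}P_{j-1}\Phi$, which involves $m-2$ derivatives of $\Phi$. By~\eqref{comm}, \eqref{eqPhi}, \eqref{Fw} and~\eqref{prod},
\[
\|\omega\Box v\|\lesssim\|\Phi\|_{m-1,\omega}+t^{-\frac94}.
\]
The commutators of $D_{X_j}$ with the other derivatives are bounded by~\eqref{prod}. Hence
\[
\|\omega D^{m-j+1}P_{j-1}\Phi\|\lesssim\|\omega D^{m-j}P_j\Phi\|+\|\Phi\|_{m-1,\omega}+t^{-\frac94}.
\]
Moreover, since $\Phi=M(x/t)F$,
\[
|D^{m-K}P_K\Phi|\lesssim|Du|+t^{-1}\mathbf 1_\Omega\sum_{i<m}|D^iF| .
\]
We chain these inequalities for $j=1,\dots,K$, and use~\eqref{Fw} and~\eqref{intPhi}. This proves~\eqref{recover}.

\textbf{Step 4.} Equation of $u$. Consider first the region $|y_k|\le\sigma t$. In the definition of $u$, we move the factor $D_{X_k}$ to the right until it acts on $F$. By Lemma~\ref{le:alg}(ii),
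\begin{equation}\label{ustruct}
u=(\text{linear in }D^{m-1}E_k)+\sum_{p+q=m-3}D^pF\star D^qE_k .
\end{equation}
We apply $\Box$, using Lemma~\ref{le:alg}(iii) and~\eqref{comm} for the first term and the Leibniz rule for the others. This gives
\[
|\Box u|\lesssim\sum_{p+q=m-1}|D^pF||D^q\Phi|\quad\text{for }|y_k|\le\sigma t .
\]
On $\Omega$, we simply use $|u|\lesssim|D^{m-1}F|$ and $\Box u=\sum_{p+q=m-1}D^pF\star D^qF$. By~\eqref{Fw},
\[
\|wu\|_{L^2(\Omega(t))}\lesssim t^{-\frac58-\frac54}=t^{-\frac{15}8},\qquad
\|w^{-1}\Box u\|_{L^2(\Omega(t))}\lesssim t^{\frac58-\frac52}=t^{-\frac{15}8}.
\]
Together with~\eqref{prod}, these bounds give
\[
\|wu\|+\|w^{-1}\Box u\|\lesssim\|\Phi\|_{m-1,w}+t^{-\frac{15}8}.
\]
By~\eqref{intPhi} and~\eqref{recover} with $\omega=w$, we obtain for every $\kappa>0$,
\begin{equation}\label{source}
\|wu\|+\|w^{-1}\Box u\|\le\kappa\|wDu\|+C_\kappa t^{-\frac{15}8}.
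\end{equation}
Also, \eqref{ustruct} and~\eqref{init} give $\|u(S)\|_1\lesssim S^{-2}$.

\textbf{Step 5.} Conclusion. Lemma~\ref{le:mor} applies to $u$, since $|F|\lesssim w^2$ by~\eqref{Fw}. We insert~\eqref{source} with $\kappa$ small, and absorb the terms containing $Du$ in the left-hand side. This gives
\[
\|Du(t)\|^2\lesssim S^{-4}+t^{-\frac{15}4}+\int_t^S(t')^{-\frac{15}4}\,dt'\lesssim t^{-\frac{11}4}.
\]
By~\eqref{recover} with $\omega=1$, we conclude that $\|\Phi(t)\|_m\lesssim t^{-\frac{11}8}$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{pr:main}}
Since $\frac{11}8>\frac54$, we can fix $T_1$, independently of $S$, so large that Lemma~\ref{le:high} gives $\|\Phi(t)\|_m\le\frac12t^{-5/4}$ on $(T^*,S]$. The same lemma gives $\|F\|_m\lesssim1$ on this interval. By \S\ref{s:cauchy}, the solution extends to times smaller than $T^*$. By continuity, \eqref{BS} still holds slightly before $T^*$. Hence $T^*=T_1$, and we set $T_{m,\beta}=T_1$. The bounds on $\Phi$ in~\eqref{unif} follow from~\eqref{timePhi}, \eqref{sob}, \eqref{low} and~\eqref{BS}. \qed

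\end{document}
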